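# Anosov Geodesic Flows and the Inverse Problem for Dynamical Zeta Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask how much of a negatively curved manifold is encoded in the Ruelle zeta function of its geodesic flow. In every dimension $d\ge3$ we prove that a Baire generic smooth metric of negative curvature is determined up to isometry by its zeta function, among all closed negatively curved $d$-manifolds. Equivalently, it is determined by the unmarked lengths of its closed geodesics. We assume no pinching, no closeness of the two metrics and no separation of the lengths. The proof differentiates the relation "having the same zeta function", and recovers from the derivative first the fundamental group and then the metric.

## 1 Introduction

In 1959 Huber [Hu] showed that the lengths of the closed geodesics of a hyperbolic surface carry the same information as the eigenvalues of its Laplacian. Both can be read off Selberg's zeta function. Twenty years later Wolpert [W] proved that, for a generic hyperbolic surface, this information determines the surface. The examples of Vignéras [V] and Sunada [Su] show that "generic" cannot be dropped.

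In variable negative curvature the natural object is Ruelle's zeta function [R],

$$\zeta_g(z)=\prod_{\tau}\big(1-e^{-z\ell(\tau)}\big)^{-1},$$

where $\tau$ runs over the prime closed orbits of the geodesic flow and $\ell(\tau)$ is the period. Giulietti, Liverani and Pollicott [GLP] proved that it is meromorphic on $\mathbb C$ when $g$ is smooth. To know $\zeta_g$ is to know the *unmarked length spectrum*, the list of the periods with their multiplicities. Here we show that Wolpert's theorem holds for this function, on the infinite dimensional space of all negatively curved metrics, in every dimension $d\ge3$.

It has long been known that such metrics admit no nontrivial deformation preserving the lengths [GK, CS]. Most later work assumes that each length is labelled by its free homotopy class. Burns and Katok [BK] conjectured that this *marked* length spectrum determines the metric. This is known for surfaces [O, C], when one metric is locally symmetric [Ha], and for nearby metrics [GL].

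Much less is known without the labels. DeWitt, Durham, Marshall Reber and O'Hare [DDMO] prove local uniqueness near metrics whose lengths are exponentially separated. That condition is $C^k$ dense [Sc] but not generic [DJ]. Humbert [Hum] proves local uniqueness near hyperbolic surfaces, and records local uniqueness near an arbitrary metric as a conjecture. Related questions for shifts and expanding maps are studied in [PW, DK].

Our plan is as follows. Suppose that every metric in an open set has a partner with the same zeta function. We first show that the partner can be differentiated with respect to the metric. As in [DDMO, DK], this rests on a Livšic theorem for finitely many orbits, combined with interpolation, and we use the elliptic estimate of [GKL]. The new point is that only *most* lengths need to be separated, and for a random metric most are.

The derivative is a linear map between tensors on the two manifolds which respects integrals over closed geodesics. Using positivity, we show that it matches the geodesics homoclinic to a closed one. The asymptotics of the lengths near these, a tool we take from [BDKL], then give a homeomorphism between the boundaries at infinity.

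The delicate step is to prove that this homeomorphism conjugates the fundamental groups. We can analyse it only along rays that do not recur too closely. In dimension at least three such rays fill large continua, and a theorem of Sierpiński finishes the argument. This recovers the marking. Since the Burns–Katok conjecture is not available, a last step uses the linear map again to produce the isometry.

Section 2 states the results and proves the main theorem from three propositions. Sections 3 and 4 construct the linear map, Sections 5 and 6 recover the marking, and Section 7 recovers the metric. The appendices contain elementary estimates, a normal form computation and a transversality argument.

## 2 Statement of Results

### 2.1 Some notation

Manifolds are closed, connected and of dimension $d\ge3$. Metrics have curvature in some interval $[-\beta_+^2,-\beta_-^2]$ with $\beta_->0$. Primes refer to a second manifold $(M',g')$.

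We write $\Gamma=\pi_1(M)$, $\partial$ for the sphere at infinity, and $x^\pm$ for the attracting and repelling fixed points of $x\in\Gamma\setminus\{1\}$. The set $\mathcal C$ of unoriented closed geodesics, iterates included, is identified with the nontrivial conjugacy classes modulo inversion. Two metrics have *the same marked lengths* if some isomorphism $\Gamma'\to\Gamma$ preserves lengths.

"Tensor" means symmetric 2-tensor, and $\int_\gamma u=\int u(\dot\gamma,\dot\gamma)\,dt$. A function is regarded as a tensor by multiplying it by a fixed smooth metric. A unit vector is *$\varrho$-close to a geodesic* if it is within $\varrho$ of one of its tangent vectors, in either orientation. We fix $\iota>0$ smaller than a quarter of the injectivity radius. The symbols $C_\#$ and $c_\#$ denote positive constants, large and small respectively, whose values may vary.

The *multipliers* $\lambda_1,\dots,\lambda_{d-1}$ of a closed geodesic of length $\ell$ are the stable eigenvalues of its Poincaré map. They satisfy $e^{-\beta_+\ell}\le|\lambda_i|\le e^{-\beta_-\ell}$. We use three generic conditions.

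- **(G1)** Distinct prime closed geodesics have incommensurable lengths.
- **(G2)** The multipliers of each prime closed geodesic are multiplicatively independent.
- **(G3)** For each prime $a\in\Gamma$, none of the linearizing coordinates $A_i$ of Lemma B.1 vanishes on $(\Gamma a^+\cup\Gamma a^-)\setminus\{a^\pm\}$.

Applied to $a^{-1}$, condition (G3) says the same of the coordinates $B_i$.

### 2.2 Theorems and Proofs

Let $\mathcal R(M)$ be the space of smooth negatively curved metrics on $M$, with the $C^\infty$ topology.

**Theorem 2.1.** *Let $d=\dim M\ge3$. There is a residual set $\mathcal G\subset\mathcal R(M)$ with the following property. If $g\in\mathcal G$, and $(M',g')$ is any smooth closed negatively curved manifold of dimension $d$ with $\zeta_{g'}=\zeta_g$, then $(M',g')$ is isometric to $(M,g)$.*

**Corollary 2.2.** *In dimension at least three, the local uniqueness conjecture [Hum, Conjecture 1.1] holds at a generic metric.*

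**Remark 2.3.** Sunada's construction works for every metric on the base, so $\mathcal G$ cannot in general be all of $\mathcal R(M)$. We do not prove local uniqueness at every metric, and we do not compare manifolds of different dimensions. Surfaces are not treated.

The proof is organized around the following notion.

**Definition 2.4.** A *linear correspondence* consists of a bijection $p:\mathcal C'\to\mathcal C$ that preserves lengths and commutes with iteration, and a linear map $L$ from smooth tensors on $M$ to $C^2$ tensors on $M'$, such that for some $N_1$

$$\|Lu\|_{C^2}\le C_\#\|u\|_{C^{N_1}},\qquad \int_{\gamma'}Lu=\int_{p\gamma'}u\quad\text{for all }\gamma'\in\mathcal C'.$$

Given $g_0\in\mathcal R(M)$ and $g_0'\in\mathcal R(M')$, let $\mathcal U$ be the $C^3$ ball of radius $\varepsilon$ about $g_0$. Let $\mathcal K$ be the set of metrics $g'$ that are divergence free with respect to $g_0'$ and satisfy $\|g'-g_0'\|_{C^{r,1/2}}\le\varepsilon$. It is compact in $C^r$. By the slice theorem [GL, Lemma 4.1], every smooth metric close enough to $g_0'$ has a pull-back in $\mathcal K$, by a diffeomorphism homotopic to the identity.

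**Proposition 2.5.** *Let $r$ be large in terms of $g_0,g_0'$, let $\varepsilon$ be small in terms of these and $r$, and let $N\ge\max\{r,10d\}$. Let $V\subset\mathcal U$ be a $C^N$ ball with smooth centre, each metric of which has the zeta function of some element of $\mathcal K$. Then there is a linear correspondence between some $g\in V$ satisfying (G2), (G3) and some $g'\in\mathcal K$.*

**Proposition 2.6.** *Let $g,g'$ be of class $C^r$, with $r$ large in terms of their curvature bounds. If $g$ satisfies (G2), (G3) and there is a linear correspondence, then $g$ and $g'$ have the same marked lengths.*

**Proposition 2.7.** *For $g$ in a residual subset of $\mathcal R(M)$, every smooth $(M',g')$ with the same marked lengths is isometric to $(M,g)$.*

It is essential that $r$ does not depend on $N$ in Proposition 2.5.

**Proof of Theorem 2.1.** There are countably many closed manifolds, so we may fix $M'$. Let $Z\subset\mathcal R(M)\times\mathcal R(M')$ consist of the pairs with the same zeta function but not the same marked lengths. By Proposition 2.7 it suffices to show that the projection of $Z$ to $\mathcal R(M)$ is meagre.

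Suppose it is not. Remove from $Z$ every member of a countable base whose intersection with $Z$ has nowhere dense projection. Some pair $(g_0,g_0')\in Z$ remains. For each neighbourhood $O$ of this pair, the projection of $Z\cap O$ is dense in a nonempty open set $U$.

Fix $r$ large and $\varepsilon$ small. If $O$ is small, the second components of $Z\cap O$ can be pulled back into $\mathcal K$. For $N$ large, $U$ contains the smooth metrics of some $C^N$ ball $V\subset\mathcal U$. Equality of zeta functions passes to uniform limits of metrics, and $\mathcal K$ is compact. Hence the hypothesis of Proposition 2.5 holds, and Proposition 2.6 gives $g\in\mathcal U$ and $g'\in\mathcal K$ with the same marked lengths.

Now let $\varepsilon\to0$. As $d\ge3$, the outer automorphism group of $\Gamma$ is finite [Gr, 5.4.A]. So one isomorphism $\Gamma'\to\Gamma$ serves for a sequence of pairs tending to $(g_0,g_0')$. It preserves the lengths of $g_0'$ and $g_0$, contradicting $(g_0,g_0')\in Z$. ∎

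## 3 Random metrics and isolated lengths

We work in the setting of Proposition 2.5, and call $g_1$ the centre of $V$. Let $(e_j)$ be an orthonormal basis of eigentensors of the connection Laplacian of $g_0$. By Weyl's law and the Sobolev inequality,

$$\|e_j\|_{C^m}\le C_m j^{1+m/d},\qquad |\langle u,e_j\rangle|\le C_m j^{-m/d}\|u\|_{C^m}.\tag{3.1}$$

Put $v_{2j}=\varepsilon_1j^{-N}e_j$. Let the $v_{2j-1}$ be small multiples of the members of a countable family of smooth tensors. We choose this family to contain, for each ball of a countable base, a $C^4$ dense set of the tensors supported in that ball. Scale so that $\sum\|v_j\|_{C^N}$ is less than $1$ and less than the radius of $V$. Set

$$g_\omega=g_1+\sum_j\omega_jv_j,\qquad\omega\in\Omega=[-1,1]^{\mathbb N},$$

with the product of the uniform measures. By Appendix C, almost every $g_\omega$ satisfies (G1)–(G3).

**Proposition 3.1.** *There is $C_0$, depending only on $g_0$, such that for almost every $\omega$ and all large integers $T$ the following holds for $g_\omega$. Outside a set $\mathcal E_T$ of at most $e^{\frac23h_{\rm top}T}$ closed geodesics, each $\gamma$ with $\ell(\gamma)\le T$ satisfies*

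$$|\ell(\gamma)-\ell(\gamma_1)|>e^{-C_0T}\qquad\text{for all }\gamma_1\in\mathcal C\setminus\{\gamma\}.$$

Put $\varrho=e^{-\sqrt T}$. Let $\mathcal E_T$ consist of the closed geodesics of length $\ell\le T$ with this property: for every $t_0$ there is $t$, at distance at least $\iota/2$ from $t_0$ in $\mathbb R/\ell\mathbb Z$, such that $\dot\gamma(t_0)$ is within $\varrho$ of $\pm\dot\gamma(t)$. It contains all the non-prime ones.

**Sub-Lemma 3.2.** $\#\mathcal E_T\le e^{(h_{\rm top}/2+o(1))T}$.

*Proof.* Cut $[0,\ell]$ into blocks of length $b=c_\#\sqrt T$ and a remainder. Choose the constant so that $\varrho$-close vectors stay $\sqrt\varrho$-close for time $b$. On each block there is a map $t\mapsto t^*=\pm t+\text{const}$, with values in $[-b,\ell+b]$, such that $\operatorname{dist}(\gamma(t),\gamma(t^*))\le\sqrt\varrho$.

At the start of the block $|t^*-t|\ge\iota/2$. This quantity never equals $\iota/2$, because $\gamma$ is minimizing at that scale. So $t^*-t$ has constant sign on each block. By symmetry, it is enough to count the geodesics for which $t^*<t$ on at least half of the blocks. Call these blocks *copied*.

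Record $\ell$ and the maps $t\mapsto t^*$ to precision $T^{-2}$, and record which blocks are copied. For each other block, for the remainder and for $[-b,0]$, record an element of a minimal $(b,\iota/10)$-spanning set of the flow. There are at most $e^{(h_{\rm top}/2+o(1))T}$ records.

Suppose two geodesics have the same record. From any time, at most $C_\#T$ applications of $t\mapsto t^*$ lead to a recorded interval, with total error $O(T^{-1})$. So the two geodesics are $\iota$-close at all times. They are then freely homotopic, hence equal. ∎

**Sub-Lemma 3.3.** *There is $C_1$, depending only on $g_0$, such that the following holds for large $T$. If $\gamma\notin\mathcal E_T$, $\ell(\gamma)\le T$, $\ell(\gamma_1)\le T+1$ and $\gamma_1$ is not an iterate of $\gamma$, then*

$$\big|\partial_{\omega_j}\big(\ell(\gamma)-\ell(\gamma_1)\big)\big|\ge e^{-C_1T}\quad\text{for some }j\le e^{C_1T}.$$

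*Proof.* Write $\mu(u)=\int_\gamma u-\int_{\gamma_1}u$. By Lemma A.1(c) there is a ball of radius $s=\varrho^2$, centred on $\gamma$, which $\gamma$ meets in a single arc.

If $\gamma_1$ misses the concentric ball of radius $s/2$, a bump function supported there has $\mu\ge c_\#s$. Otherwise $\gamma_1$ has an arc of length $s/4$ in the ball of radius $3s/4$. Let $Y$ be its normal Fermi coordinate relative to $\gamma$. Then $|Y''|\le C_\#|Y|$, and $|Y|+|Y'|\ge e^{-C_\#T}$ by Lemma A.1(b). Hence $\int|Y|^2\ge c_\#s^3e^{-C_\#T}$. In this case take a bump function times the squared distance to the arc of $\gamma$.

Either way we obtain $u$ with $\|u\|_{C^{N-3}}\le e^{o(T)}$ and $|\mu(u)|\ge e^{-C_2T}$, where $C_2$ depends only on $g_0$.

Expand $u$ in the $e_j$. By (3.1), the terms with $j>J$ contribute at most $e^{o(T)}J^{-N/2d}$ to $\mu(u)$. Take $J=e^{2d(C_2+1)T/N}$. Since $\sum|\langle u,e_j\rangle|\le e^{o(T)}$, some $j\le J$ has $|\mu(e_j)|\ge e^{-(C_2+1)T}$. Finally, the derivative in $\omega_{2j}$ is $\frac12\varepsilon_1j^{-N}\mu(e_j)$, and $j^{-N}\ge e^{-2d(C_2+1)T}$. ∎

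*Proof of Proposition 3.1.* Fix two classes and let $\varphi$ be the difference of their lengths. By Lemma A.1(a), $|\partial_{\omega_j}^2\varphi|\le C_\#T$. Cut a coordinate line into intervals of length $c_\#e^{-C_1T}/T$. On any interval where $|\partial_{\omega_j}\varphi|$ reaches $e^{-C_1T}$, it stays above half that value. Thus

$$\mathbb P\big(|\varphi|\le e^{-C_0T},\ |\partial_{\omega_j}\varphi|\ge e^{-C_1T}\big)\le C_\#Te^{(2C_1-C_0)T}.$$

There are at most $e^{C_\#T}$ relevant triples $(\gamma,\gamma_1,j)$. For $C_0$ large, the Borel–Cantelli lemma and the two sub-lemmata conclude. The other iterates of $\gamma$ cause no problem, since their lengths differ from $\ell(\gamma)$ by at least the systole. ∎

## 4 The linear correspondence

### 4.1 Sampling

In this subsection $g'\in\mathcal K$, and $T$ is large. We are given at most $e^{\frac23h_{\rm top}T}$ *exceptional* closed geodesics. We say that $f$ is *$(\epsilon,T)$-small* if $|\int_\gamma f|\le\epsilon$ for all the other closed geodesics of length at most $T$. Put $\|If\|=\sup_\gamma\ell(\gamma)^{-1}|\int_\gamma f|$.

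**Lemma 4.1.** *There is $c_1>0$, depending only on $g_0'$, such that every $(\epsilon,T)$-small $f\in C^1(SM')$ satisfies*

$$\|If\|\le C_\#\big(\epsilon+e^{-c_1T}\|f\|_{C^1}\big).$$

*Proof.* Fix a Markov coding for $g_0'$. By structural stability it also codes $g'$, with uniform bounds on the return times and on the Hölder exponent. Consider the graph whose edges are the admissible words of length $2R+1$. The integral of $f$ over one return is within $C_\#e^{-c_\#R}\|f\|_{C^1}$ of a function $F$ of the edge. Any two vertices are joined by a path of at most $3R$ edges. A closed geodesic of length at most $T$ is coded by at most $C_\#T$ closed paths.

Fix a vertex $o$ and take $R=\lfloor cT\rfloor$. Let $q$ be a closed path at $o$ with at most $6R+1$ edges. There are at least $e^{h_{\rm top}T-C_\#R-o(T)}$ closed paths $y$ at $o$ such that $qy$ has period at most $T$. If $c$ is small, we can therefore choose $y$ so that neither $y$ nor $qy$ is exceptional. Then

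$$|F(q)|=|F(qy)-F(y)|\le\epsilon':=2\epsilon+C_\#Te^{-c_\#R}\|f\|_{C^1}.$$

Join $o$ to each vertex and back by fixed paths. The last bound shows that $F$ is within $2\epsilon'$ of a coboundary on every edge. Every closed geodesic has an iterate coded by a closed path, and the lemma follows. ∎

**Lemma 4.2.** *There is $\nu=\nu(r)$, tending to $0$ as $r\to\infty$, with the following property. If the tensor $h\in C^r$ is divergence free with respect to $g_0'$ and $(\epsilon,T)$-small, then*

$$\|h\|_{C^2}^{1+\nu}\le C_\#\big(\epsilon+e^{-c_1T}\|h\|_{C^2}\big)\|h\|_{C^r}^{\nu}.\tag{4.1}$$

*Proof.* Let $\bar h$ and $\operatorname{Var}(h)$ be the mean and the asymptotic variance of $v\mapsto h(v,v)$ for the Liouville measure. By [GKL, Lemmata 2.1 and 2.2 and the proof of the latter],

$$\|h\|^2_{H^{-1/2}}\le C_\#\big(\operatorname{Var}(h)+\bar h^2\big),$$

uniformly over the smooth metrics in a $C^\infty$ neighbourhood of $g_0'$. Such a neighbourhood contains the smooth metrics of a $C^r$ ball if $r$ is large. The variance is a second derivative of the pressure, so in a fixed symbolic model it depends continuously on the metric in $C^4$. By approximation, the inequality holds for $g'$.

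We have $|\bar h|\le\|Ih\|$. By the closing lemma, the integral of $h$ over an orbit segment of length $t\ge1$ is at most $t\|Ih\|+C_\#\|h\|_{C^1}$. Exponential mixing [L] then gives

$$\operatorname{Var}(h)\le C_\#\big(t\|Ih\|^2+t^{-1}\|h\|_{C^1}^2\big).$$

Optimizing in $t$, we get $\|h\|^2_{H^{-1/2}}\le C_\#\|Ih\|\,\|h\|_{C^1}$. Now use Lemma 4.1 and interpolate $H^{d+2}\subset C^2$ between $H^{-1/2}$ and $H^r$. ∎

We set $c=\min\{c_1/2C_0,\,1/2\}$ and require $r$ to be so large that $\nu<c/10$.

### 4.2 Proof of Proposition 2.5

The pairs $(\omega,g')\in\Omega\times\mathcal K$ with $\zeta_{g_\omega}=\zeta_{g'}$ form a compact set that projects onto $\Omega$. Choose a Borel section. By Lusin's theorem it is continuous on a compact set $E$ of positive measure. We may assume that (G1)–(G3) and Proposition 3.1 hold on $E$.

By Vitali's covering lemma and Fubini's theorem, the points of $E$ at which the $j$-th coordinate slice of $E$ has density less than $j^{-2}$ in some centred interval have measure at most $C_\#j^{-2}$. Apply Borel–Cantelli for large $j$, and Lebesgue's density theorem for the others. We find $\omega\in E$ such that, for every $j$ and every $i\ge i_j=\lceil C_\#\log(j+1)\rceil$, the $j$-th coordinate can be moved within $E$ by an amount $t_i$ with

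$$2^{-(1+\nu)i}\le|t_i|\le2^{-i}.$$

Let $g=g_\omega$ and let $g'$ be its partner. By (G1) there is a unique length-preserving bijection $p:\mathcal C'\to\mathcal C$, and it commutes with iteration. Fix $j$. For $t=t_i$, write the partner of $g+tv_j$ as $g'+h_t$. Then $h_t\to0$ as $t\to0$, uniformly in $j$. The constants below do not depend on $j$.

Let $\delta\ge\max\{|t|,\|h_t\|_{C^2}\}$ be small, and put $T=\lfloor(\log\delta^{-1})/2C_0\rfloor$. Suppose $\ell(\gamma')\le T$ and $p\gamma'\notin\mathcal E_T$. The length of $\gamma'$ for $g'+h_t$ is the length of some $\gamma_1$ for $g+tv_j$. For $g$, the lengths of $\gamma_1$ and $p\gamma'$ differ by at most $C_\#T\delta<e^{-C_0T}$. Thus $\gamma_1=p\gamma'$, and Lemma A.1(a) gives

$$\Big|\int_{\gamma'}h_t-t\int_{p\gamma'}v_j\Big|\le C_\#T\big(t^2+\|h_t\|_{C^2}^2\big).\tag{4.2}$$

First suppose that $\|h_t\|_{C^2}\ge|t|$ and take $\delta=\|h_t\|_{C^2}$. Then (4.1) gives $\delta^{1+\nu}\le C_\#(T|t|+\delta^{1+c})$. Since $\nu<c$, the last term can be absorbed. Hence, for all small $t$,

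$$\|h_t\|_{C^2}\le|t|^{1-2\nu}.\tag{4.3}$$

Next put $w_i=h_{t_i}/t_i$, so that $\|w_i\|_{C^2}\le2^{4\nu i}$ and $\|w_i\|_{C^r}\le C_\#4^{i}$. Use (4.2) for $t_i$ and $t_{i+1}$, with $\delta=2^{-(1-2\nu)i}$. It shows that $w_i-w_{i+1}$ is $(C_\#i2^{-(1-4\nu)i},T)$-small. By (4.1),

$$\|w_i-w_{i+1}\|_{C^2}^{1+\nu}\le C_\#\big(i2^{-(1-6\nu)i}+2^{-(c-7\nu)i}\big).$$

So $w_i$ converges in $C^2$ to a divergence free tensor $Lv_j$. Its norm is at most $\|w_{i_j}\|_{C^2}+C_\#\le C_\#j^{C_\#}$.

For each fixed $\gamma'$, condition (G1) shows that $\gamma_1=p\gamma'$ once $t$ is small. Dividing the resulting Taylor expansion by $t$ and using (4.3), we get $\int_{\gamma'}Lv_j=\int_{p\gamma'}v_j$. Finally $\|Le_j\|_{C^2}$ grows at most polynomially in $j$. By (3.1), the series $Lu=\sum\langle u,e_j\rangle Le_j$ defines a linear correspondence. ∎

## 5 Homoclinic geodesics

In this section and the next we prove Proposition 2.6. Let $a\in\Gamma$ be prime, of length $\ell$, and let $a'\in\Gamma'$ satisfy $pa'=a$. Put $\Gamma_*=\Gamma\setminus\langle a\rangle$.

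### 5.1 Matching the excursions

For $x\in\Gamma_*$, let $w(x)$ be the projection of the geodesic from $a^-$ to $xa^+$. It determines the double coset $\langle a\rangle x\langle a\rangle$. We call these homoclinic geodesics *direct*. The other geodesics homoclinic to $a$ leave and return along opposite orientations of $a$. Set

$$\tau(x)=\lim_{n\to\infty}\big(\ell(xa^n)-n\ell\big).$$

If $H^\pm$ are the horospheres centred at $a^\pm$ through a point of the axis, then $\tau(x)$ is the time that $w(x)$ takes from $H^-$ to $xH^+$.

Consider a sequence of closed geodesics $x_1a^{n_1}\cdots x_qa^{n_q}$, where the $x_i\in\Gamma_*$ are fixed and the *gaps* $n_i$ have fixed signs and satisfy $|n_i|\to\infty$. It shadows $q$ homoclinic geodesics $w_1,\dots,w_q$, its *excursions*. Integrals of Lipschitz even functions vanishing on $a$ converge along the sequence to $\sum_i\int_{w_i}$. The number of non-direct excursions is even.

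Call a sequence of closed geodesics *tame* if the times spent outside a fixed small neighbourhood of $\pm\dot a$ can be covered by boundedly many unit intervals. Its terms are then products of boundedly many factors $xa^n$, with $x$ in a finite set. If they are distinct and are not iterates of $a$, a subsequence therefore has the form above.

Let $\mathcal T$ be the space of smooth tensors vanishing near $a$. The functional $\sum\int_{w_i}$ on $\mathcal T$ determines the $w_i$ with their multiplicities, since distinct homoclinic geodesics meet in a countable set. For $u\in\mathcal T$ we have $\int_{a'}Lu=0$. Subtracting a coboundary from $v\mapsto Lu(v,v)$, we obtain an even function $f_u$ on $SM'$ that vanishes on $a'$ and satisfies

$$\|f_u\|_{C^2}\le C_\#\|u\|_{C^{N_1}},\qquad\int_{\gamma'}f_u=\int_{p\gamma'}u.$$

**Lemma 5.1.** *A sequence $\gamma_n'$ is tame if and only if $p\gamma_n'$ is tame.*

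*Proof.* Take a function $u\ge0$ in $\mathcal T$ that equals $1$ outside a very thin neighbourhood of $a$. Then $\int_\gamma u\ge c_0>0$ unless $\gamma$ is an iterate of $a$, and a sequence in $M$ is tame exactly when these integrals are bounded. If $\gamma_n'$ is tame, then $\int_{\gamma_n'}f_u$ is bounded.

Conversely, suppose $\gamma'$ lies outside the given neighbourhood of $a'$ at $D$ times that are at least $1$ apart. For fixed small $\epsilon$, at least $c_\epsilon D$ of these vectors lie in one $\epsilon$-ball. They cut $\gamma'$ into loops. By the closing lemma, each loop is shadowed by a closed geodesic that is not an iterate of $a'$. The integral of $f_u$ over the loop is thus at least $c_0-C_\#\epsilon\ge c_0/2$. Hence $\int_{\gamma'}f_u\ge c_\epsilon c_0D/2$. ∎

**Lemma 5.2.** *For each $x\in\Gamma_*$ there is $x'\in\Gamma_*'$ such that $p(x'a'^n)=xa^n$ for all large $n$. Consequently $\tau'(x')=\tau(x)$, and $\int_{w'(x')}f_u=\int_{w(x)}u$ for $u\in\mathcal T$.*

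*Proof.* The sequence $p^{-1}(xa^n)$ is tame. A subsequence has the form $x_1'a'^{n_1}\cdots x_q'a'^{n_q}$, and its excursions satisfy $\sum\int_{w_i'}f_u=\int_{w(x)}u$.

Now let the $n_i$ range over *all* integers with the same signs and $|n_i|\ge n_0$. As $n_0\to\infty$ the images under $p$ are tame, and their only possible list of excursions is $w(x)$. So for large $n_0$ they all have the form $xa^j$.

Our family contains at least $c_\#S^q$ geodesics of length at most $S$, since a geodesic determines its large gaps up to order and a bounded error. There are at most $C_\#S$ possible images. As $p$ is injective, $q=1$.

After inverting if necessary, $p(x'a'^n)=xa^{j(n)}$ for all large $n$. Comparing lengths shows that $j(n)-n$ is eventually constant, and we absorb this constant into $x'$. ∎

### 5.2 Multipliers and coordinates

We now use Lemma B.1, with $K$ so large that its error terms, for either metric, are negligible compared with every $\lambda_i^n$. This choice depends only on the curvature bounds.

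**Lemma 5.3.** *For some prime $a$, the geodesics $a$ and $a'$ have the same multipliers.*

*Proof.* Let $a$ be any prime element. The pairs $(xa^+,x^{-1}a^-)$ are dense in $\partial\times\partial$, so some $x$ has $A_i(x)B_i(x)\ne0$ for all $i$. Each $\lambda_i^n$ then occurs in the expansion of $\ell(xa^n)=\ell'(x'a'^n)$. Hence

$$\lambda_i=\prod_j(\lambda_j')^{k_{ij}}\quad\text{with integers }k_{ij}\ge0.$$

By (G2) the matrix $(k_{ij})$ is invertible, so all its column sums are at least $1$. Unless it is a permutation matrix, some column sum is at least $2$, and then $\prod|\lambda_i|\le e^{-\beta_-'\ell}\prod|\lambda_j'|$.

This cannot hold for every $a$. Indeed, for both metrics the series $\sum_{a}e^{-s\ell(a)}\prod_i|\lambda_i(a)|$ has abscissa of convergence $0$, because minus the logarithm of the unstable Jacobian has pressure zero. ∎

We fix such an $a$ from now on, and put $\kappa=\max|\lambda_i|$. Part (b) of Lemma B.1 applies to both metrics.

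**Proposition 5.4.** *After possibly inverting $a'$ and rescaling the coordinates $A_i',B_i'$, there is a bijection $\psi:\Gamma_*\to\Gamma_*'$ such that*

$$A'\circ\psi=A,\qquad B'\circ\psi=B,\qquad\tau'\circ\psi=\tau,\qquad\int_{w'(\psi x)}f_u=\int_{w(x)}u\quad(u\in\mathcal T).$$

*Proof.* Products of vectors are taken coordinatewise. Lemma 5.2 and Lemma B.1 give $A'(x')B'(x')=A(x)B(x)$. By (G3), no coordinate of these vectors vanishes.

*Step 1: two excursions.* Fix $x_1,x_2\in\Gamma_*$. By Lemma 5.1, for large $n,m$,

$$p(x_1'a'^nx_2'a'^m)=x_1a^{n_1}x_2a^{n_2},$$

where $n_1,n_2\to\infty$ as $n,m\to\infty$. Comparing lengths gives $n_1+n_2=n+m$.

Fix a small $\epsilon>0$ and a large $S=n+m$, and let $n$ range over $[\epsilon S,2\epsilon S]$. Put $n_*=\min\{n_1,n_2\}$. By (B.1),

$$D_n'(x_1',x_2')=D_{n_*}(x_1,x_2)+O(e^{-c_\#S}),$$

or the same holds with $D_{n_*}(x_2,x_1)$ on the right. For small $\epsilon$ the error is $O(\kappa^{Kn})$.

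By (G2), the multipliers of modulus $\kappa$ are a single real number, or a single conjugate pair whose argument is an irrational multiple of $\pi$. So each of these three sequences is comparable to $\kappa^n$ outside a set of indices of arbitrarily small density. Since $p$ is injective, the map $n\mapsto n_*$ is at most two to one. Therefore $|n_*-n|\le C_\#$ for at least half of our values of $n$.

Letting $S\to\infty$, we find a set of $n$ of positive upper density on which $n_*-n$ is a constant $k$ and the order of $x_1,x_2$ is fixed. On this set two expansions agree up to $O(\kappa^{Kn})$.

It follows that their coefficients agree. Otherwise the leading term of their difference would be $n^j\sum c_\mu\mu^n$, summed over numbers $\mu$ of equal modulus. No ratio of two of these is a root of unity, by (G2). By equidistribution, such a sum can be $o(|\mu|^n)$ only along a set of density zero.

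So in the group $(\mathbb C^*)^{d-1}/\langle(\lambda_i)\rangle$ the product $B'(x_1')A'(x_2')$ equals either $B(x_1)A(x_2)$ or $B(x_2)A(x_1)$.

*Step 2: definition of $\psi$.* In the same group put $\alpha(x)=A'(x')/A(x)$ and $\beta(x)=A'(x')/B(x)$. Step 1 and the identity $A'B'=AB$ show that any two elements have the same $\alpha$ or the same $\beta$. If the union of two equivalence relations contains all pairs, then one of them does. So $\alpha$ or $\beta$ is constant.

Inverting $a'$ and all the $x'$ exchanges $A'$ and $B'$, so we may assume that $\alpha$ is constant. After rescaling, $\alpha=1$. Define $\psi(x)$ to be the conjugate of $x'$ by a power of $a'$ for which $A'(\psi x)=A(x)$. The four identities follow.

An element of $\Gamma_*$ is determined by its values of $A$ and $\tau$. Hence $\psi$ is injective and commutes with multiplication by $a$ on either side.

*Step 3: surjectivity.* Let $x'\in\Gamma_*'$ be arbitrary. By Lemma 5.1, $\int_{w'(x')}f_u=\sum_{i=1}^q\int_{w_i}u$ for some homoclinic geodesics $w_i$, with $q\ge1$. Choose $y$ so that $w(y)$ is none of them, and put

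$$\gamma_n=p\big(x'a'^n\psi(y)a'^n\big).$$

Along a subsequence, $\gamma_n$ has the excursions $w_1,\dots,w_q,w(y)$. Its $q+1$ gaps have absolute values summing to $2n+O(1)$. Lemma B.1(d), applied in $M'$, gives

$$\Big|\int_{\gamma_n}u-\int_{w(y)}u-\sum_i\int_{w_i}u\Big|\le C_\#n\kappa^n\|u\|_{C^{N_1}}.\tag{5.1}$$

Take a small ball that $w(y)$ crosses once and that is disjoint from $a$ and the $w_i$. The integrals of finitely many smooth tensors supported there form local coordinates on the geodesic arcs near that of $w(y)$, because their first variations separate Jacobi fields. By (5.1), the arc of $\gamma_n$ in this ball is within $C_\#n\kappa^n$ of $w(y)$. Lemma B.1(c) and (G3) then show that the two gaps adjacent to $w(y)$ are at least $n-C_\#\log n$.

If $q\ge2$, there is a third gap, of size at most $C_\#\log n$. By Lemma B.1(c), some tangent vector of $\gamma_n$ is then not $n^{-C_\#}$-close to $a$ or to any of the excursions. Lemma A.1(c) provides a ball of radius $n^{-C_\#}$ centred on $\gamma_n$ and missing all these curves. A bump function on this ball contradicts (5.1).

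So $q=1$, and $w_1=w(x)$ is direct by parity. For large $n$ we then have $p(x'a'^n)=xa^j=p(\psi(x)a'^j)$ for some $j$. Therefore $x'\in\langle a'\rangle\psi(x)\langle a'\rangle$. ∎

## 6 The marking

The map $F=A'^{-1}\circ A$ extends to a homeomorphism $\partial\to\partial'$. It is locally bi-Hölder away from $a^-$, and it satisfies

$$F(xa^+)=\psi(x)a'^+,\qquad F\circ a=a'\circ F.$$

We must show that $F$ conjugates $\Gamma'$ to $\Gamma$.

For $\eta\ne a^-$, let $\tilde\gamma_\eta$ be the geodesic from $a^-$ to $\eta$ that crosses $H^-$ at time $0$, and let $\gamma_\eta$ be its projection. Let $\operatorname{dist}_t(\eta,\xi)$ be the distance from $\tilde\gamma_\eta(t)$ to $\tilde\gamma_\xi(t)$ inside their common horosphere. These horospheres have uniformly bounded geometry, and

$$e^{\beta_-s}\operatorname{dist}_t\le\operatorname{dist}_{t+s}\le e^{\beta_+s}\operatorname{dist}_t\qquad(s\ge0).$$

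**Definition 6.1.** The point $\eta$ is *fresh* if, for every $\delta>0$ and all large $t$, the vector $\dot\gamma_\eta(t)$ is not $e^{-\delta t}$-close to $\gamma_\eta|_{(-\infty,t-\iota]}$.

In particular a fresh ray is not $e^{-\delta t}$-close to $a$ at large times $t$. A fixed point of a nontrivial element of $\Gamma$ is not fresh.

### 6.1 Continua of fresh points

**Lemma 6.2.** *Given $\xi\in\partial$ and $\epsilon>0$, there is an $\epsilon$-dense continuum in $\partial\setminus\{a^-,\xi\}$ consisting of fresh points.*

*Proof.* Since $d\ge3$, there is an $\epsilon/2$-dense continuum $X_0$ in $\partial\setminus\{a^-,\xi\}$. We work in a compact neighbourhood of it that avoids these two points.

Suppose $\eta$ is not fresh. Then for some $\delta>0$ and arbitrarily large integers $k$ there are $s\in[-k,k-\iota]$ and $y\in\Gamma\setminus\{1\}$ such that $\dot{\tilde\gamma}_\eta(k)$ is within $e^{-\delta k}$ of $\pm y\dot{\tilde\gamma}_\eta(s)$. We may take $s\ge-k$ because earlier times are exponentially close to the axis of $a$. With the minus sign, $\eta$ is exponentially close to $ya^-$ in $\operatorname{dist}_k$. With the plus sign it is exponentially close to $y^+$, by the closing lemma.

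Let $\Phi_k$ be the set of points $ya^-$ and $y^+$ that arise in this way from some $\eta$, with $e^{-\delta k}$ replaced by a small constant. Over a $\operatorname{dist}_k$-ball of bounded radius, the segments $\tilde\gamma_\eta[-k,k]$ stay a bounded distance apart, so only $C_\#k$ elements $y$ occur. Thus a unit ball contains at most $C_\#k$ points of $\Phi_k$. Moreover $\eta$ is fresh as soon as

$$\operatorname{dist}_k(\eta,\Phi_k)\ge e^{-\sqrt k}\quad\text{for all large }k.\tag{6.1}$$

Take $k_0$ large and define

$$b_i=\lfloor k_i^{1/4}\rfloor,\qquad k_{i+1}=k_i+b_i,\qquad r_i=e^{-\beta_+b_i},\qquad\varrho_i=r_i/10k_i^2.$$

Let $\Psi_i$ be the union of the $\Phi_k$ with $k_i\le k<k_{i+1}$. In the metric $\operatorname{dist}_{k_i}$, a ball of radius $r_i$ contains at most $k_i^2$ points of $\Psi_i$.

Given a continuum $X_i$, consider in this metric the closed balls of radius $\varrho_i$ about the finitely many points of $\Psi_i$ within distance $1$ of $X_i$. Whenever two balls meet, replace them by a ball containing both whose radius is the sum of their radii. By induction the radii never exceed $k_i^2\varrho_i=r_i/10$. We end with disjoint balls.

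To obtain $X_{i+1}$, remove from $X_i$ the interior of each ball that it meets, and add the boundary sphere of that ball. These spheres have dimension $d-2\ge1$, so $X_{i+1}$ is again a continuum. It is within Hausdorff distance $r_i$ of $X_i$, and at distance at least $\varrho_i$ from $\Psi_i$.

All later modifications together have size at most $2r_ie^{-\beta_-b_i}\le\varrho_i/2$ in $\operatorname{dist}_{k_i}$. So the $X_i$ converge to a continuum satisfying (6.1). It is as close to $X_0$ as we wish if $k_0$ is large. ∎

### 6.2 Fresh orbits go to orbits

Fix $z'\in\Gamma'$ and put $\sigma=F^{-1}z'F$.

**Lemma 6.3.** *If $\eta$ is fresh and $\sigma\eta\ne a^-$, then $\sigma\eta\in\Gamma\eta$.*

*Proof.* Unit unstable discs become uniformly dense under the flow. So for large $k$ we can choose $x_k\in\Gamma_*$ with

$$\operatorname{dist}_k(x_ka^+,\eta)\le1,\qquad\tau(x_k)=k+O(1),\qquad B(x_k)=O(1).$$

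Thus $w_k=w(x_k)$ follows $\gamma_\eta$ up to time $k$ and then converges to $a$. Put $y_k=\psi^{-1}(z'\psi(x_k))$ and $\hat w_k=w(y_k)$.

In $M'$, the two corresponding homoclinic geodesics lift to the geodesics from $a'^-$ and from $z'^{-1}a'^-$ to $F(x_ka^+)$. These are forward asymptotic, and their common endpoint tends exponentially fast to $F\eta$. The difference of the integrals of a Lipschitz function along them is a Hölder function of that endpoint. By Proposition 5.4, for some $b\in\mathbb R$,

$$y_ka^+=\sigma(x_ka^+),\qquad\tau(y_k)-\tau(x_k)\to b,\qquad|B(y_k)-B(x_k)|\le C_\#e^{-c_\#k},\tag{6.2}$$

and, for $j\le k$ and $u\in\mathcal T$,

$$\Big|\int_{\hat w_k}u-\int_{w_k}u-\int_{\hat w_j}u+\int_{w_j}u\Big|\le C_\#e^{-c_\#j}\|u\|_{C^{N_1}}.\tag{6.3}$$

*Step 1. There is $c_2>0$ such that, if $\sqrt k\le j\le k$, every tangent vector of $\hat w_k$ is $e^{-c_2j}$-close to $w_k$, $\hat w_j$ or $a$.*

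Outside a portion of length $C_\#k$, these curves lie within $e^{-k}$ of $a$. If the claim failed, Lemma A.1(c) would give a ball of radius $c_\#e^{-c_2j}/k$ centred on $\hat w_k$ and missing all three. For small $c_2$, a nonnegative bump function on it violates (6.3).

*Step 2. Fix a small $\delta>0$, and put $j=\lfloor\delta k/4\rfloor$ and $I=[\delta k,(1-\delta)k]$. Let $\delta'>0$. For large $k$ and $s\in I$, the vector $\dot w_k(s)$ is not $e^{-\delta'k}$-close to $a$, to $w_j$, to the part $|t-s|\ge\iota$ of $w_k$, or to $\hat w_j$.*

We may assume that $\delta'$ is much smaller than $\delta$. In the first three cases, flow the two close vectors for a time $c_\#\delta'k$, if necessary, to move the second one away from the closing time $j$ or $k$. Both vectors are then exponentially close in $k$ to $\gamma_\eta$ or to $a$, and this contradicts freshness. The same argument applies on a slightly larger interval than $I$.

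In the last case, a segment of $w_k$ of length $c_\#\delta'k$ is $e^{-\delta'k/2}$-close to $\hat w_j$. Apply Step 1 to the pair $(j,i)$, where $i=\lfloor\delta''k\rfloor$ and $\delta''$ is much smaller than $\delta'$. Our segment is then $2e^{-c_2i}$-close to the union of $w_j$, $a$ and $\hat w_i$.

The first two are already excluded. So is the part of $\hat w_i$ that is $e^{-i}$-close to $a$. What remains of $\hat w_i$ has length at most $C_\#i$, much less than the length of our segment. By the pigeonhole principle, two well separated times of the segment have $C_\#e^{-c_2i}$-close tangent vectors, up to sign. This too has been excluded.

*Step 3.* Lift $\hat w_k$ and $w_k$ to geodesics ending at $a^+$, and parametrize the first so that they are forward asymptotic. By (6.2) they are $e^{-c_\#k}$-close from time $(1-c_\#)k$ on. For small $\delta$, their distance on $[(1-\delta)k,\infty)$ is therefore less than $\varrho=e^{-c_2j/2}$.

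Suppose that it equals $\varrho$ at some $s\in I$. At that time the tangent vector of $\hat w_k$ is at distance comparable to $\varrho$ from the nearby piece of $w_k$. By Step 2 it is farther still from the rest of $w_k$, from $\hat w_j$ and from $a$. This contradicts Step 1. So the two lifts are $\varrho$-close on $[\delta k,\infty)$.

*Step 4.* Put $z_k=y_kx_k^{-1}$. By Step 3, the point $z_k\tilde\gamma_{x_ka^+}(t)$ is $o(1)$-close to $\tilde\gamma_{y_ka^+}(t+b)$ for $t\ge\delta k$. Since $\sigma$ is Hölder near $\eta$, the geodesic $\tilde\gamma_{y_ka^+}$ is $o(1)$-close to $\tilde\gamma_{\sigma\eta}$ on $[0,c_3k]$, where $c_3<1$ does not depend on $\delta$. Take $\delta<c_3/4$. Then

$$\operatorname{dist}\big(z_k\tilde\gamma_\eta(t),\tilde\gamma_{\sigma\eta}(t+b)\big)=o(1)\quad\text{for }t\in[c_3k/3,\,c_3k/2].$$

The intervals for $k$ and $k+1$ overlap. Thus $z_k^{-1}z_{k+1}$ moves a point by less than $\iota$, and is trivial. So $z_k$ is eventually a constant $z$, and $\sigma\eta=\lim y_ka^+=z\eta$. ∎

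### 6.3 Proof of Proposition 2.6

Let $X$ be a continuum given by Lemma 6.2, with $\xi=\sigma^{-1}a^-$. By Lemma 6.3 it is covered by the countably many closed sets

$$\{\eta\in X:\sigma\eta=z\eta\},\qquad z\in\Gamma.$$

These are pairwise disjoint, because fixed points are not fresh. Sierpiński's theorem [Si] says that a continuum cannot be partitioned into countably many closed sets unless only one of them is nonempty. Hence $\sigma$ agrees on $X$ with a single element $z_\epsilon\in\Gamma$.

As $\epsilon\to0$ the $z_\epsilon$ stay in a finite set, since $\Gamma$ acts properly on triples of distinct points of $\partial$. Therefore $\sigma\in\Gamma$.

So $\rho(z')=F^{-1}z'F$ defines an injective homomorphism $\Gamma'\to\Gamma$, with $\rho(a')=a$. For $x'\in\Gamma_*'$ we have $\rho(x')a^+=\psi^{-1}(x')a^+$, so $\rho(x')\in\psi^{-1}(x')\langle a\rangle$. Thus $\rho$ is onto, and

$$\int_{w'(x')}f_u=\int_{w(\rho x')}u.$$

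Apply this to $x'=z'^k$, with $z'\in\Gamma_*'$. Divide by $k$ and let $k\to\infty$. We obtain $\int_{pz'}u=\int_{\rho z'}u$ for all $u\in\mathcal T$, so $pz'=\rho z'$ in $\mathcal C$. Hence $\rho$ preserves lengths. ∎

## 7 The isometry

We now prove Proposition 2.7. All metrics in this section are smooth.

Suppose the proposition fails. By countability we may fix $M'$ and $\rho$ such that a nonmeagre set of metrics $g$ have a non-isometric partner $g'$ with the same lengths under $\rho$. These pairs form a Borel set. By the Jankov–von Neumann theorem [Ke], the partner can be chosen Baire measurably. It then depends continuously on $g$ in a set $Y$ that is comeagre in some open set. By Appendix C we may assume that (G2) holds on $Y$.

Fix a countable dense set of smooth tensors. By the Kuratowski–Ulam theorem [Ke], there is $g\in Y$ such that, for each $u$ in this set, $g+tu\in Y$ for a dense set of small $t$. Let $g'$ be the partner of $g$. The argument of Section 4.2 applies with $(g_0,g_0')=(g,g')$ and with no exceptional geodesics, since the lengths are now matched by $\rho$. For each such $u$ it gives a divergence free tensor $Lu\in C^2$ with

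$$\int_{\gamma'}Lu=\int_{\rho\gamma'}u\quad\text{for all }\gamma'.\tag{7.1}$$

Equality of the marked lengths yields a bi-Hölder conjugacy $\Psi:SM\to SM'$ of the geodesic flows $\phi_t,\phi_t'$, which induces the boundary map $F$ of $\rho^{-1}$ (see [Ha]). We shall show that $g$ and $g'$ are isometric, which is the desired contradiction.

### 7.1 Smoothness of the conjugacy

**Lemma 7.1.** *$\Psi$ is a $C^\infty$ diffeomorphism.*

*Proof.* The proof of Lemma 5.3 applies with $x'=\rho^{-1}x$, and gives a prime $a$ with the same multipliers as $a'$. The sequences $D_n(x_1,x_2)$ are defined by marked lengths, so

$$B_i(x_1)A_i(x_2)=B_i'(x_1')A_i'(x_2')\quad\text{for all }x_1,x_2.$$

By density, $A_i'\circ F$ and $B_i'\circ F$ are nonzero constant multiples of $A_i$ and $B_i$. Thus $\Psi$ and its inverse are smooth along the strong stable and strong unstable leaves of a point $v_0$ of $a$.

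Fix $m>\beta_+'/\beta_-$. Let $M_j$ be the supremum of the $m$-th derivative of $\Psi$, in uniform leaf charts, on the ball of radius $j$ about $v_0$ in its unstable leaf. Differentiate the identity $\Psi=\phi_t'\circ\Psi\circ\phi_{-t}$, where $t$ is a large multiple of $\ell(a)$.

The term containing $D^m\Psi$ has coefficient at most $C_me^{(\beta_+'-m\beta_-)t}\le1/2$. Every other term is a product of derivatives of $\Psi$ of orders less than $m$, whose orders sum to at most $m$. If $\alpha$ is a Hölder exponent of $\Psi$, interpolation bounds $D^i\Psi$ by $C_\#(1+M_j)^{(i-\alpha)/(m-\alpha)}$. So for some $\theta<1$ and all large $j$,

$$M_{j+1}\le\tfrac12M_j+C_\#(1+M_j)^\theta.$$

Hence the $M_j$ are bounded.

The leaf is dense, so by the Arzelà–Ascoli theorem $\Psi$ is uniformly smooth along all strong unstable leaves. The same holds for the stable leaves, and for $\Psi^{-1}$. Smoothness along the flow is clear, and Journé's lemma [J] concludes. ∎

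Since $\Psi$ preserves the flow and both strong foliations, it preserves the contact forms: $\Psi^*\alpha'=\alpha$.

### 7.2 The fibres

Let $V_v$ be the tangent space at $v$ to the fibre of $SM\to M$.

**Lemma 7.2.** *For each nonzero $\xi\in V_v$ there is $t\in\mathbb R$ such that $D\phi_t'D\Psi\,\xi$ is tangent to a fibre of $SM'$.*

*Proof.* We recall the following facts from [DZ], [Gu] and [GKL, Section 2]. Let $R_\pm$ be the regular parts at $z=0$ of the resolvents $f\mapsto\int_0^\infty e^{-zt}f\circ\phi_{\pm t}'\,dt$, and put $\Pi=R_++R_-$.

- The operators $R_\pm$ extend, sequentially continuously, to distributions whose wave front set lies in a given closed cone disjoint from $E_s^*\cup E_u^*$.
- A covector outside $E_s^*\cup E_u^*$ lies in $\operatorname{WF}(R_+f)$ only if its forward orbit meets $\operatorname{WF}(f)$. The same holds for $R_-$ and the backward orbit.
- $\Pi$ annihilates coboundaries with Hölder primitive.
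- Let $\pi_2^*$ lift tensors to functions on the unit tangent bundle. Then $\pi_{2*}(\Pi+1\otimes1)\pi_2^*$ has a pseudodifferential left inverse $Q$ on divergence free tensors.

Lifts of tensors have wave front set in the conormal bundle of the fibres, which avoids $E_s^*\cup E_u^*$.

By (7.1) and Livšic's theorem, the function

$$f=(\pi_2^*u)\circ\Psi^{-1}-\pi_2^*Lu$$

has mean zero and satisfies $\Pi f=0$. Therefore

$$Lu=Q\pi_{2*}(\Pi+1\otimes1)\big[(\pi_2^*u)\circ\Psi^{-1}\big].$$

This formula extends $L$ to all distributions $u$. By density, $f$ still has mean zero and $\Pi f=0$. So $b=R_+f=-R_-f$ solves $X'b=-f$, where $X'$ generates $\phi_t'$.

The form $d\alpha$ identifies $\xi$ with a covector $\zeta$ that annihilates the flow direction and the fibre. Let $\zeta_t'$ be the orbit of $\zeta_0'=\Psi_*\zeta$. Suppose the lemma fails for $\xi$. Then no $\zeta_t'$ is conormal to the fibres of $SM'$. As $g$ has no conjugate points, $\zeta_t'\notin\operatorname{WF}(f)$ for $t\ne0$.

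The two formulae for $b$ give $\zeta_t'\notin\operatorname{WF}(b)$ for all $t\ne0$. Integrate $X'b=-f$ over a short time interval $[-\epsilon,\epsilon]$. It follows that

$$\zeta\notin\operatorname{WF}\Big(\int_{-\epsilon}^{\epsilon}(\pi_2^*u)\circ\phi_t\,dt\Big)\quad\text{for every distribution }u.$$

This is false, because the local ray transform on functions is elliptic. Explicitly, take $u=\varphi g$, where the wave front set of $\varphi$ is the single ray in $T^*M$ that lifts to $\zeta$. ∎

*End of the proof of Proposition 2.7.* The space $D\Psi V_v$ is Lagrangian, so its focal times are isolated. By Lemma 7.2 it is a countable union of the subspaces that focus at these times. It therefore equals one of them: there is $t(v)$ such that $D\phi_{t(v)}'D\Psi V_v$ is tangent to a fibre.

There are no other focal times, because $g'$ has no conjugate points. Focal points persist under perturbation, and the matrix Jacobi field has invertible derivative where it vanishes. Hence $t(v)$ is a smooth function.

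Put $\Theta(v)=\phi_{t(v)}'\Psi(v)$, and let $\pi'$ be the projection to $M'$. For $\xi\in V_v$ we have

$$d(\pi'\Theta)\,\xi=dt(\xi)\,\Theta(v).$$

Suppose $dt$ is nonzero somewhere along a fibre. Locally in that fibre, $\pi'\Theta=c(t)$ for a curve $c$, and $\Theta=\dot c(t)$. So $\Theta$ is constant on the level sets of $t$. These have dimension $d-2\ge1$, and $\Theta=\phi_t'\circ\Psi$ is injective on them. This is impossible.

Thus $t$ is a function on $M$, and $\Theta$ covers a smooth map $\theta:M\to M'$. It maps each fibre injectively into a sphere of the same dimension, hence onto it. The identity $\Theta^*\alpha'=\alpha+dt$ says that $d\theta^*$ carries the unit cosphere of $g'$ onto the unit cosphere of $g$ translated by $dt$. The image is symmetric about the origin, so $dt=0$.

It follows that $\theta$ is a local isometry and that $d\theta=\Theta$. Since $t$ is constant, $\Theta$ is bijective. So $\theta$ is an isometry. ∎

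## Appendices

### A Closed geodesics: a toolbox

**Lemma A.1.** *The following hold, with constants uniform on a $C^3$ neighbourhood of a negatively curved metric.*

*(a) Along $g+tv$ we have $\partial_t\ell(\gamma)=\frac12\int_\gamma v$ and $|\partial_t^2\ell(\gamma)|\le C_\#\ell(\gamma)\|v\|_{C^1}^2$.*

*(b) If two closed geodesics of length at most $T$ have different images, then no tangent vector of one is $e^{-C_\#T}$-close to the other.*

*(c) Let $Z$ be a union of $T$ geodesic segments of length at most $\iota$. Suppose $v$ is not $\varrho$-close to any of them, even after they are prolonged by $\iota/2$ at both ends. Then some point $\gamma_v(t)$, with $|t|\le\iota/4$, is at distance at least $c_\#\varrho/T$ from $Z$.*

*Proof.* (a) The first formula is the first variation of length. The normal variation field of the closed geodesic solves $Y''+RY=O(\|v\|_{C^1})$. Negative curvature gives $\int(|Y|^2+|Y'|^2)\le C_\#\ell\|v\|_{C^1}^2$. Now differentiate the first formula.

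(b) Otherwise two lifts stay very close for time $3T$ in both directions. The commutator of the corresponding deck transformations then moves a point by less than $\iota$. So they commute, and have the same axis.

(c) If $\gamma_v$ is within $s$ of one segment at two times $t_1<t_2$, then $v$ is $C_\#s/(t_2-t_1)$-close to its prolongation. So each segment excludes a set of times of measure at most $C_\#s/\varrho$. ∎

### B Passages near a closed geodesic

Let $a$ be prime, of length $\ell$, and put $\kappa=\max|\lambda_i|$. Fix $K$, and let the metric be $C^r$ with $r$ large in terms of $K$ and $\beta_+/\beta_-$. We say that a sequence *has an expansion* if it equals

$$\sum_\mu q_\mu(n)\mu^n+O(\kappa^{Kn}),$$

where the sum is finite, each $\mu$ is a nonempty product of multipliers, and the $q_\mu$ are polynomials. Put

$$D_n(x_1,x_2)=\tau(x_1a^nx_2)-n\ell-\tau(x_1)-\tau(x_2).$$

**Lemma B.1.** *(a) The sequences $\ell(xa^n)-n\ell-\tau(x)$ and $D_n(x_1,x_2)$ have expansions. Uniformly in large $n$,*

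$$\ell(x_1a^nx_2a^m)=(n+m)\ell+\tau(x_1)+\tau(x_2)+D_n(x_1,x_2)+O(e^{-c_\#m}).\tag{B.1}$$

*Suppose in addition that the multipliers are multiplicatively independent.*

*(b) There are homeomorphisms $A:\partial\setminus\{a^-\}\to\mathbb R^{d-1}$ and $B:\partial\setminus\{a^+\}\to\mathbb R^{d-1}$ whose complex eigencoordinates satisfy*

$$A_i\circ a=\lambda_iA_i,\qquad B_i\circ a^{-1}=\lambda_iB_i.$$

*Viewed on the strong unstable and stable leaves of a point of the axis, they are $C^1$ diffeomorphisms, and $C^\infty$ if the metric is. Write $A(x)=A(xa^+)$ and $B(x)=B(x^{-1}a^-)$. The coefficients of $\lambda_i^n$ in the two expansions are $B_i(x)A_i(x)$ and $B_i(x_1)A_i(x_2)$.*

*(c) Assume (G3). Consider a sequence of closed geodesics with an excursion $w$ between the gaps $n$ and $m$. At a fixed point of $w$, its distance from $w$ in the unit tangent bundle is comparable to $\kappa^{|n|}+\kappa^{|m|}$.*

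*(d) If $f\in C^2(SM)$ vanishes on $a$, then*

$$\Big|\int_{x_1a^nx_2a^n}f-\int_{w(x_1)}f-\int_{w(x_2)}f\Big|\le C_\#n\kappa^n\|f\|_{C^2}.$$

*Proof.* We use the symplectic Sternberg theorem [BLW], in which the loss of derivatives is controlled by $\beta_+/\beta_-$. It gives Darboux coordinates $(s,u)$ on a transversal, as smooth as we need, in which the return map is $DW$. Here $D$ is the semisimple part of the linearization. The map $W$ is the time one map of a $D$-invariant polynomial Hamiltonian with nilpotent quadratic part. The axes are the stable and unstable manifolds. Sliding the transversal along the flow, we may assume that the contact form restricts to $s\cdot du$.

Suppose an orbit goes from $(s_0,u_0)$ to $(s_1,u_1)$ in time $t$. Invariance of the contact form gives

$$d(t+s_0\cdot u_0)=u_0\cdot ds_0+s_1\cdot du_1.$$

So $t+s_0\cdot u_0$, as a function of $(s_0,u_1)$, is a generating function. Call it $S_n$ for $n$ turns around $a$, and $S_x$ for the excursion $w(x)$. The latter is defined near $(0,0)$, by transversality of the stable and unstable manifolds, once $x$ has been multiplied on both sides by powers of $a$ so as to fit the chart. We have $S_x(0,0)=\tau(x)$. The partial derivatives of $S_x$ there are the exit point on the $u$-axis and the entry point on the $s$-axis.

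The length of a concatenation is the critical value of the sum of its generating functions, minus the sum of the products $s\cdot u$ at the junctions.

Let $\Lambda$ be the restriction of $D^{-1}$ to the $u$-axis. Since $D$ and $W$ commute,

$$S_n(s,u)=n\ell+\hat S_n(s,\Lambda^nu),$$

where $\hat S_n$ generates $W^n$. The map $W$ acts unipotently on the finite dimensional spaces of polynomials of given $D$-weight, taken modulo a power of $u$. Hence the Taylor coefficients of $\hat S_n$ in its second variable are polynomials in $(n,s)$. On the exponentially small region concerned, the constants in the Taylor remainders grow at most like powers of $n$.

So $S_n-n\ell$ has an expansion, together with its derivatives. When it is replaced by zero, the critical point is nondegenerate. Taylor's formula for the critical value now gives (a). The first order term is the value of $S_n-n\ell$ at the entry and exit points.

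If the multipliers are independent, the Hamiltonian depends only on the products $s_iu_i$, and the return map is linear on the axes. The coordinates on the axes, extended by equivariance, are $A$ and $B$. They are the Sternberg linearizations of the two contractions. Moreover

$$S_n=n\ell+\sum_i\lambda_i^ns_iu_i+\cdots,$$

and all omitted terms contain at least two multipliers. This proves (b).

Along a passage of $n$ turns, the eigencoordinates satisfy

$$s_i(j)=\lambda_i^js_i(0)\big(1+O(n\kappa^n)\big),\qquad u_i(j)=\lambda_i^{n-j}u_i(n)\big(1+O(n\kappa^n)\big).$$

The orbits near an excursion are parametrized by the two variables of its generating function. These are the value $s(n)$ at the end of the preceding passage and the value $u(0)$ at the start of the next. By (G3) their slowest components have the sizes stated in (c).

For (d), let $\hat f$ be the integral of $f$ over one return. Then

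$$\hat f(s,u)-\hat f(s,0)-\hat f(0,u)=O(|s||u|)\,\|f\|_{C^2},$$

and $|s||u|=O(\kappa^n)$ at each of the $n$ turns. The entry and exit points, and the excursions themselves, are displaced by $O(\kappa^n)$. Summing these errors gives (d). ∎

### C Transversality

We show that almost every $g_\omega$ satisfies (G1)–(G3). Each condition asks that countably many quantities avoid null sets. By Fubini's theorem, it suffices to show that at every $\omega$ each quantity is a $C^1$ submersion in finitely many of the coordinates $\omega_j$.

For (G1), use a tensor supported in a ball that meets one of the two geodesics and not the other.

For (G2), take Fermi coordinates $(t,y)$ along a short embedded arc of $a$, with momenta $\eta$ dual to $y$. Varying the components $g^{00}$, $g^{0i}$ and $g^{ij}$ adds an arbitrary time dependent quadratic form in $(y,\eta)$ to the Hamiltonian, without moving $a$. So the differential of the linearized Poincaré map with respect to the metric is onto the symplectic Lie algebra (compare [KT]). By density it is onto on the span of finitely many $v_j$. Each multiplicative relation defines a closed null subset of the hyperbolic symplectic matrices. The same argument shows that (G2) is residual in $\mathcal R(M)$.

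For (G3), take a ball disjoint from $a$ that the homoclinic geodesic in question crosses once. Perturbations supported there leave the coordinates near $a$ unchanged. The variation field of the homoclinic geodesic is the bounded solution of $Y''+RY=G$, where the forcing term $G$ can be prescribed on the arc in the ball. Before that arc, $Y$ is an unstable Jacobi field, and every such field occurs. Hence some $v_j$ supported in the ball gives $A_i$ a nonzero derivative. ∎

## References

- [BDKL] P. Bálint, J. De Simoi, V. Kaloshin, M. Leguil, *Marked length spectrum, homoclinic orbits and the geometry of open dispersing billiards*, Comm. Math. Phys. 374 (2020).
- [BLW] A. Banyaga, R. de la Llave, C. E. Wayne, *Cohomology equations near hyperbolic points and geometric versions of Sternberg linearization theorem*, J. Geom. Anal. 6 (1996).
- [BK] K. Burns, A. Katok, *Manifolds with non-positive curvature*, Ergodic Theory Dynam. Systems 5 (1985).
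- [C] C. Croke, *Rigidity for surfaces of non-positive curvature*, Comment. Math. Helv. 65 (1990).
- [CS] C. Croke, V. Sharafutdinov, *Spectral rigidity of a compact negatively curved manifold*, Topology 37 (1998).
- [DDMO] J. DeWitt, S. Durham, J. Marshall Reber, T. A. O'Hare, *A finite Livshits theorem and local length spectrum rigidity*, arXiv:2609.23762.
- [DJ] D. Dolgopyat, D. Jakobson, *On small gaps in the length spectrum*, J. Mod. Dyn. 10 (2016).
- [DK] K. Drach, V. Kaloshin, *Unmarked spectral rigidity of expanding circle maps*, arXiv:2511.17452.
- [DZ] S. Dyatlov, M. Zworski, *Dynamical zeta functions for Anosov flows via microlocal analysis*, Ann. Sci. Éc. Norm. Supér. 49 (2016).
- [GLP] P. Giulietti, C. Liverani, M. Pollicott, *Anosov flows and dynamical zeta functions*, Ann. of Math. 178 (2013).
- [Gr] M. Gromov, *Hyperbolic groups*, in Essays in Group Theory, Springer, 1987.
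- [Gu] C. Guillarmou, *Invariant distributions and X-ray transform for Anosov flows*, J. Differential Geom. 105 (2017).
- [GKL] C. Guillarmou, G. Knieper, T. Lefeuvre, *Geodesic stretch, pressure metric and marked length spectrum rigidity*, Ergodic Theory Dynam. Systems 42 (2022).
- [GL] C. Guillarmou, T. Lefeuvre, *The marked length spectrum of Anosov manifolds*, Ann. of Math. 190 (2019).
- [GK] V. Guillemin, D. Kazhdan, *Some inverse spectral results for negatively curved 2-manifolds*, Topology 19 (1980).
- [Ha] U. Hamenstädt, *Cocycles, symplectic structures and intersection*, Geom. Funct. Anal. 9 (1999).
- [Hu] H. Huber, *Zur analytischen Theorie hyperbolischer Raumformen und Bewegungsgruppen*, Math. Ann. 138 (1959).
- [Hum] T. Humbert, *Local unmarked length spectrum rigidity for hyperbolic surfaces*, arXiv:2609.29188.
- [J] J.-L. Journé, *A regularity lemma for functions of several variables*, Rev. Mat. Iberoamericana 4 (1988).
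- [Ke] A. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.
- [KT] W. Klingenberg, F. Takens, *Generic properties of geodesic flows*, Math. Ann. 197 (1972).
- [L] C. Liverani, *On contact Anosov flows*, Ann. of Math. 159 (2004).
- [O] J.-P. Otal, *Le spectre marqué des longueurs des surfaces à courbure négative*, Ann. of Math. 131 (1990).
- [PW] M. Pollicott, H. Weiss, *Free energy as a dynamical invariant (or can you hear the shape of a potential?)*, Comm. Math. Phys. 240 (2003).
- [R] D. Ruelle, *Zeta-functions for expanding maps and Anosov flows*, Invent. Math. 34 (1976).
- [Sc] E. Schenck, *Exponential gaps in the length spectrum*, J. Mod. Dyn. 16 (2020).
- [Si] W. Sierpiński, *Un théorème sur les continus*, Tôhoku Math. J. 13 (1918).
- [Su] T. Sunada, *Riemannian coverings and isospectral manifolds*, Ann. of Math. 121 (1985).
- [V] M.-F. Vignéras, *Variétés riemanniennes isospectrales et non isométriques*, Ann. of Math. 112 (1980).
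- [W] S. Wolpert, *The length spectra as moduli for compact Riemann surfaces*, Ann. of Math. 109 (1979).
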